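# Asymptotic stability of all thermal equilibria of the relativistic Vlasov–Maxwell–Landau system in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the relativistic Vlasov–Maxwell–Landau system in a bounded $C^{1,1}$ domain of arbitrary topology, with a specularly reflecting, perfectly conducting wall. We prove that every thermal equilibrium is asymptotically stable. The equilibrium may rotate, be non-neutral, and carry electric and magnetic fields of any size. The perturbation needs four time derivatives and no normalization of its conserved quantities. With $m$ time derivatives it decays like $t^{-m/2}$.

## 1. Introduction

### 1.1 The system

Let $\Omega\subset\mathbb R^3$ be a bounded connected $C^{1,1}$ domain, with outer normal $\mathbf n$ and boundary components $\Gamma_0,\dots,\Gamma_I$. There are finitely many species $s$, with masses $m_s>0$ and charges $e_s\ne0$. Put $p_0=(m_s^2+|p|^2)^{1/2}$ and $v=p/p_0$. We usually omit $s$, and momentum integrals include the sum over species unless $s$ is displayed. The system is
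$$
\begin{gathered}
\partial_tF+v\cdot\nabla_xF+e(\mathbf E+v\times\mathbf B)\cdot\nabla_pF=\operatorname{div}_p\!\int\Phi(p,q)\big(\nabla F(p)F(q)-F(p)\nabla F(q)\big)dq,\\
\partial_t\mathbf E-\operatorname{curl}\mathbf B=-\!\int evF\,dp,\quad \partial_t\mathbf B+\operatorname{curl}\mathbf E=0,\quad \operatorname{div}\mathbf E=\!\int eF\,dp,\quad\operatorname{div}\mathbf B=0,\\
F(x,p)=F(x,O_xp),\quad \mathbf E\times\mathbf n=0,\quad \mathbf B\cdot\mathbf n=0\quad\text{on }\partial\Omega,
\end{gathered}\tag{1}
$$
where $O_x=\mathrm{Id}-2\mathbf n\otimes\mathbf n$. The kernel is $\Phi_{ss'}(p,q)=c_{ss'}\Phi^1(p/m_s,q/m_{s'})$ with $c_{ss'}=c_{s's}>0$. For unit masses, with $z=p_0q_0-p\cdot q$,
$$
\Phi^1=\frac{z^2\,S}{p_0q_0(z^2-1)^{3/2}},\qquad S=(z^2-1)\mathrm{Id}-(p-q)\otimes(p-q)+(z-1)(p\otimes q+q\otimes p).
$$

### 1.2 Previous results

Strain and Guo [SG] proved stability of the uniform Jüttner state in a periodic box. In a bounded domain, local well-posedness is due to Dong, Guo, Ouyang and Yastrzhembskiy [DGOY].

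The best global result I know is that of Dong, Guo and Yastrzhembskiy [DGY]. It treats two species near the uniform neutral Jüttner state with **zero field**, and it assumes:

- (a) $\partial\Omega$ is connected, and the magnetic flux through every cut of $\Omega$ vanishes.
- (b) The data have exactly the masses, energy and angular momentum of that state.
- (c) The data are compatible and small up to an even number $m\ge20$ of time derivatives.

For $m\ge24$ and $0<n\le m-5$, they bound the energy of order $n$ by $C(1+t)^{-(m-4)/n}$. Assumption (a) excludes the toroidal field of a tokamak, however weak.

Related works treat the electrostatic model [DGO], the Landau equation without fields [GHJO, KS, OW], and collisionless magnetized equilibria [NS, Z].

### 1.3 Equilibria and invariants

Let $\mathcal R$ be the space of infinitesimal rigid motions tangent to $\partial\Omega$. Let $\mathfrak H$ be the finite-dimensional space of curl-free, divergence-free fields tangent to $\partial\Omega$.

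A **thermal equilibrium** is a stationary solution $(M,E_*,B_*)$ of (1) with
$$
M_s=\exp\big(\alpha_s(x)-\beta(p_0-u(x)\cdot p)\big),\qquad \beta>0,\quad u\in\mathcal R,\quad \max_{\overline\Omega}|u|<1,\tag{2}
$$
where $\alpha_s\in W^{2,6}$ and $E_*,B_*\in W^{1,6}$. These spaces define the distance between equilibria. The form (2) is the one dictated by the H-theorem.

One example is a neutral uniform Jüttner state with $E_*=0$ and any $B_*\in\mathfrak H$, such as a toroidal field of arbitrary strength. Proposition 9 constructs rotating and non-neutral examples.

The **invariants** $\mathcal I$ of a state are:

- the masses $\iint F_s$;
- the wall charges $\int_{\Gamma_i}\mathbf E\cdot\mathbf n$, for $1\le i\le I$;
- the fluxes $\int\mathbf B\cdot\mathfrak h$, for $\mathfrak h\in\mathfrak H$;
- the energy and angular momenta $\iint(cp_0+R\cdot p)F+Q_{c,R}(\mathbf E,\mathbf B)$, for $(c,R)\in\mathbb R\times\mathcal R$.

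Here
$$Q_{c,R}(E,B)=\int_\Omega \tfrac c2(|E|^2+|B|^2)+R\cdot(E\times B).$$

### 1.4 The perturbation equation

Write $F=M+\sqrt Mf$, $\mathbf E=E_*+E$, $\mathbf B=B_*+B$, and put $\Psi=(E,B)$, $U=(f,\Psi)$. Define
$$
\rho=\int e\sqrt Mf\,dp,\quad j=\int ev\sqrt Mf\,dp,\quad E'=E+u\times B,\quad H'=B-u\times E,
$$
$$
T_0=v\cdot\nabla_x,\quad T=T_0+e(E_*+v\times B_*)\cdot\nabla_p,\quad \mathfrak m=\tfrac\beta2(v-u),\quad D=\nabla_p+\mathfrak m.
$$
Stationarity means $TM=0$. Then (1) becomes
$$
(\partial_t+T+L)f-\beta e\sqrt M(v-u)\cdot E'=D^*G,\qquad \partial_tE-\operatorname{curl}B=-j,\qquad\partial_tB+\operatorname{curl}E=0,\tag{3}
$$
with $G=\mathcal G(U,f)$. Here $Lf=D^*(\sigma Df-\mathcal Kf)$ and
$$
\begin{gathered}
\sigma=\int\Phi M(q)\,dq,\qquad \mathcal Kf=\sqrt{M(p)}\int\Phi\,(\sqrt MDf)(q)\,dq,\\
\mathcal G(U,g)=\big(\xi[f]+e(E+v\times B)\big)g-\sigma[f](\nabla_p-\mathfrak m)g,\\
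\sigma[f]=\int\Phi\sqrt Mf\,dq,\qquad \xi[f]=\int\Phi\,\nabla_q(\sqrt Mf)\,dq.
\end{gathered}\tag{4}
$$

We write $\|\cdot\|$ for $L^2$ norms, and
$$\|g\|_{r,\theta}=\|\langle p\rangle^\theta g\|_{L^r_{x,p}},\quad \|g\|_{1;r,\theta}=\|(g,\nabla_pg)\|_{r,\theta},\quad \|U\|_{r,\theta}=\|f\|_{r,\theta}+\|\Psi\|_{L^r}.$$
Let $V=L^2_xH^1_p$ and
$$\mathcal H=\{U\in L^2:\operatorname{div}E=\rho,\ \operatorname{div}B=0,\ B\cdot\mathbf n=0\}.$$
Let $\mathcal T$ be the space of compactly supported Lipschitz functions on $\overline\Omega\times\mathbb R^3$ satisfying the specular condition.

A **solution** of (3) is a function $U\in C_t\mathcal H$ with $f\in L^2_{t,\rm loc}V$ that satisfies (3) weakly. The kinetic equation is tested against $\mathcal T$ and Faraday's law against $H^1(\Omega)$, without boundary terms. This encodes the boundary conditions.

A datum $U_0\in\mathcal H$ is **compatible of order $m$** if there are $U_1,\dots,U_m\in\mathcal H$ with the following property. For $k<m$, we have $f_k\in V$, and (3) holds weakly with $(U,\partial_tU,G)$ replaced by $(U_k,U_{k+1},G_k)$, where
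$$G_k=\sum_i\binom ki\mathcal G(U_i,f_{k-i}).$$
For example, data in $\mathcal H\cap C_c^\infty$ are compatible of every order.

Define exponents $r_\ell,\bar r_\ell$ by the following table.

| $\ell$ | 0 | 1 | 2 | 3 | $\ge4$ |
|---|---|---|---|---|---|
| $14/r_\ell$ | 7 | 6 | 4 | 2 | 1 |
| $14/\bar r_\ell$ | 7 | 5 | 3 | 1 | 0 |

The size of the datum is
$$
[U_0]_{m,\theta}=\|U_m\|+\sum_{\ell=1}^m\big(\|U_{m-\ell}\|_{\bar r_\ell,\theta}+\|f_{m-\ell}\|_{1;r_\ell,\theta}\big).
$$

### 1.5 The result

**Theorem 1.** Let $(M,E_*,B_*)$ be any thermal equilibrium, let $m\ge4$ be an integer, and let $U_0$ be compatible of order $m$.

**(A)** There are $\theta,\varepsilon_0,C>0$, independent of $U_0$ and uniform over compact sets of equilibria, with the following property. Suppose the datum has the same invariants as the equilibrium and $\varepsilon=[U_0]_{m,\theta}\le\varepsilon_0$. Then there is a global solution $U\in C^m([0,\infty);\mathcal H)$, and
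$$
\sup_t\big(\|U\|_{\infty,2}+\|f\|_{1;14,4}\big)+\Big(\int_0^\infty\sum_{k\le m}\|\partial_t^kf\|_V^2+\sum_{k<m}\|\partial_t^k\Psi\|^2\,dt\Big)^{1/2}\le C\varepsilon,\tag{5}
$$
$$
\|\partial_t^kU(t)\|\le C\varepsilon(1+t)^{-(m-k)/2},\qquad 0\le k\le m.\tag{6}
$$
The solution is strong: $\nabla_p^2f$ and $T_0f$ belong to $L^\infty_tL^2$. It is unique among solutions for which the supremum in (5) is finite on bounded time intervals. If $F(0)\ge0$, then $F(t)\ge0$.

**(B)** Fix $\delta>0$, and define $\varepsilon$ with the weight $e^{\delta|p|}$ in place of $\langle p\rangle^\theta$. If $\varepsilon$ is small enough, no condition on the invariants is needed. There is a thermal equilibrium within distance $C\varepsilon$ of $(M,E_*,B_*)$ that has the invariants of the datum, and the conclusions of (A) hold relative to it.

**What is new.**

1. The theorem covers all thermal equilibria, with fields of any size.
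2. Assumptions (a) and (b) are removed.
3. The number of time derivatives drops from 20 to 4.
4. The energy of order $n$ decays like $t^{-(m-n)}$ instead of $t^{-(m-4)/n}$.
5. The dissipation in (5) loses no derivative of $f$ and one of $(E,B)$. In [DGY] the densities lose two, $B$ loses three and $E$ loses four.

The smallness conditions differ in form. Ours uses weighted $L^r$ norms, while [DGY] uses weighted $L^2$ norms of at least 20 derivatives and assumes higher norms finite. I do not claim that $m=4$ or the rate (6) is optimal. The rate of $t^{-1/2}$ per derivative is the familiar regularity-loss rate for Vlasov–Maxwell–Boltzmann without boundaries [DS].

**Method and credit.** The main new step is Proposition 6, an estimate that is uniform in the time frequency. The scheme of propagating time derivatives and descending through steady estimates comes from [DGOY, DGY]. The mirror extension comes from [GHJO, DGOY], and macroscopic equations combined with compactness come from [G, SG]. The use of a space-time negative-norm inequality in hypocoercivity follows [AAMN].

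## 2. Preliminaries

The exponent $K$ may change from line to line. Hölder's inequality gives
$$\|g\|_{r,\theta}\lesssim\|g\|_{r',\theta+2},\qquad 2\le r\le r'\le\infty.\tag{7}$$
We use four known facts.

**(F1)** [AS, ABDG] Let $2\le r\le6$. Suppose $Z,\operatorname{curl}Z,\operatorname{div}Z\in L^r(\Omega)$, and $Z\cdot\mathbf n=0$ or $Z\times\mathbf n=0$. Then these three norms control $\|Z\|_{W^{1,r}}$. Moreover
$$\|\nabla Z\|^2\le\|\operatorname{curl}Z\|^2+\|\operatorname{div}Z\|^2+C\|Z\|^2_{L^2(\partial\Omega)}.$$

**(F2)** (Nečas; see [AG].) On a bounded Lipschitz domain, $\|g\|_{H^k}\lesssim\|(g,\nabla g)\|_{H^{k-1}}$ for $k=0,-1$. Second derivatives of a vector field are combinations of derivatives of its symmetric gradient. Hence also
$$\|Z\|\lesssim\|(Z,\operatorname{sym}\nabla Z)\|_{H^{-1}}.$$

**(F3)** On $\mathbb R^6$, let $S_t=e^{-t(w\cdot\nabla_y-\Delta_w)}$ and $\mathsf R_\lambda=\int_0^\infty e^{-\lambda t}S_t\,dt$. Kolmogorov's Gaussian kernel gives, for $i,i'\in\{0,1\}$ and $r\le r'$,
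$$\|\nabla_w^iS_t\operatorname{div}_w^{i'}\|_{L^r\to L^{r'}}\lesssim t^{-(i+i')/2-6(1/r-1/r')}.$$
The operators $\nabla_w\mathsf R_\lambda\operatorname{div}_w$ and $\nabla_w^2\mathsf R_\lambda$ are bounded on $L^r$ for $1<r<\infty$, uniformly in $\lambda>0$. Solutions of the resolvent equation are unique in $L^2_yH^1_w$. These are the stationary forms of the results in [DY, §2].

**(F4)** [L, SG] For $p\neq q$, the matrix $\Phi^1(p,q)$ is nonnegative, with kernel spanned by $v(p)-v(q)$. Also $\int\Phi^1e^{-q_0}dq\ge c\,\mathrm{Id}$, uniformly in $p$.

### Collision estimates

We have
$$|\Phi|+|\nabla_{p,q}\Phi|\lesssim\langle q\rangle^K\big(1+|p/m_s-q/m_{s'}|^{-2}\big).\tag{8}$$
To check this, take unit masses and ignore powers of $q_0$.

- If $p_0\le8q_0$, then $z-1\approx|p-q|^2$, $|S|\lesssim|p-q|^2$ and $|\nabla z|+|\nabla S|\lesssim|p-q|$.
- If $p_0\ge8q_0$, then $z\ge p_0/(2q_0)\ge4$, $z+|\nabla z|\lesssim p_0$ and $|S|+|\nabla S|\lesssim p_0^2$.

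By (8), $\sigma$ is bounded and Lipschitz. The lower bound in (F4) persists when $q$ is restricted to a large ball, so $\sigma$ is uniformly elliptic. Since $u\cdot\mathbf n=0$, we have $\sigma(x,O_xp)=O_x\sigma(x,p)O_x$ on $\partial\Omega$.

Integration by parts in $q$ and Young's inequality give, for $2\le r\le\infty$ and every $\theta\geq 0$,
$$\|\mathcal Kf\|_{r,\theta}+\|(\sigma[f],\xi[f])\|_{r,-2}\lesssim\|f\|_{r,-\theta},\qquad\|(\sigma[f],\xi[f])\|_{\infty,0}\lesssim\|f\|_{\infty,0}.\tag{9}$$
Therefore, for all $\theta,\theta'\ge0$,
$$\|\mathcal G(U,g)\|_{r,\theta}\lesssim\|U\|_{\infty,0}\|g\|_{1;r,\theta},\tag{10a}$$
$$\|\mathcal G(U,g)\|_{r,\theta}\lesssim\|U\|_{r',-\theta'}\|g\|_{1;r'',\theta+4}\quad\text{if }\ \tfrac1{r'}+\tfrac1{r''}\le\tfrac1r\le\tfrac12.\tag{10b}$$
Collisions conserve momentum and energy. Thus, at each $x$ and for $b\in\mathbb R^3$, $c\in\mathbb R$,
$$\int\sqrt M\,\mathcal G(U,f)\cdot(b+cv)\,dp=c\,j\cdot E+b\cdot(\rho E+j\times B).\tag{11}$$

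Let $P$ be the $L^2_p$-orthogonal projection onto the functions $\sqrt{M_s}(a_s+b\cdot p+cp_0)$, and put $f^\perp=f-Pf$.

**Lemma 2.** The operator $L:V\to V'$ is symmetric, $LP=0$, and $(Lf,f)\ge c\|f^\perp\|_V^2$. For $\varpi=\min(\langle p\rangle,N)^\theta$ with $\theta\ge0$, uniformly in $N\ge1$,
$$(Lf,\varpi^2f)\ge c\|\varpi f\|_V^2-C\|\langle p\rangle^{-1/2}\varpi f\|^2.$$

*Proof.* We work at fixed $x$. We have
$$\|Dg\|^2=\|\nabla_p g\|^2+\int(|\mathfrak m|^2-\operatorname{div}_p\mathfrak m)g^2.$$
Since $|u|<1$, the bracket is bounded below by a positive constant for large $p$. Also
$$(\sigma Df,D(\varpi^2f))=(\sigma D(\varpi f),D(\varpi f))-(\sigma f\nabla\varpi,f\nabla\varpi).$$
Together with (9), these identities prove the weighted inequality.

For $f=\sqrt Mh$,
$$(Lf,f)=\tfrac12\iint M(p)M(q)\,\Phi:(\nabla h(p)-\nabla h(q))^{\otimes2}\ge0.$$
Suppose this vanishes, and write $\nabla h_s=g_s(v)$. Then $g_s(v)-g_{s'}(v')$ is parallel to $v-v'$ almost everywhere.

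Take three generic non-collinear points $v_i$. The constants in $g_1(v_i)-g_1(v_k)=c_{ik}(v_i-v_k)$ must agree. After subtracting a common function $b+cv$ from all the $g_s$, we have $g_1(v_i)=0$. Then $g_s(v)$ is parallel to all three vectors $v-v_i$, so it vanishes. Hence the null space is the range of $P$.

If coercivity failed, there would be $x_n\to x$ and $f_n=f_n^\perp$ with $\|f_n\|_{H^1_p}=1$ and $(L_{x_n}f_n,f_n)\to0$. The forms depend continuously on $x$ in norm. So any weak limit lies in the null space and is orthogonal to it, and is therefore zero. This contradicts the weighted inequality with $\varpi=1$, by Rellich's theorem. ∎

### Field identities

Solutions of Maxwell's equations with our constraints and boundary conditions satisfy
$$\frac d{dt}Q_{c,R}(\Psi)=-\int c\,j\cdot E+R\cdot(\rho E+j\times B).\tag{12}$$
Indeed, the Poynting vector is tangent to the wall, the Maxwell stress on the wall is normal, $R$ is tangent, and $\nabla R$ is skew. For $L^2$ solutions, mollify in time and use (F1).

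For $u\in\mathcal R$ put $\mathcal L_uZ=u\cdot\nabla Z-Z\cdot\nabla u$. Then
$$\operatorname{curl}(u\times Z)=u\operatorname{div}Z-\mathcal L_uZ,\qquad\nabla(u\cdot Z)=u\times\operatorname{curl}Z+\mathcal L_uZ.\tag{13}$$

## 3. The kinetic operator with specular reflection

**Charts.** Parametrize $\partial\Omega$ locally by $\phi(y')$. With a mollifier $\eta$, put
$$X(y)=\phi(y')-y_3\int\eta(\zeta)\,\mathbf n(\phi(y'-y_3\zeta))\,d\zeta.$$
The integral is Lipschitz and has second derivatives $O(1/|y_3|)$. So $X$ is a local $C^{1,1}$ diffeomorphism, and $\Omega$ corresponds to $y_3>0$. On $y_3=0$ we have $O_x\nabla X=\nabla X\,O$, where $O=\operatorname{diag}(1,1,-1)$. In the interior take $X=\mathrm{id}$.

For each species use coordinates $x=X(y)$, $v=\nabla X(y)w$. Put
$$\varrho=\langle p\rangle,\qquad\Theta=\partial w/\partial p,\qquad A=\Theta\sigma\Theta^{T},\qquad dx\,dp=\mathcal J\,dy\,dw.$$
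Then $\mathcal J\approx\varrho^5$, $\varrho^{-6}\lesssim A\lesssim1$ and $|\nabla_{y,w}A|\lesssim\varrho^K$. The operator $T_0$ equals $w\cdot\nabla_y$ plus a bounded drift in $w$.

Suppose $f\in V$ is supported in the chart and satisfies, against $\mathcal T$,
$$T_0f-\operatorname{div}_p(\sigma\nabla_pf)=\operatorname{div}_pG+h.\tag{14}$$
Then $\tilde f=\mathcal Jf$ satisfies
$$w\cdot\nabla_y\tilde f-\operatorname{div}_w(A\nabla_w\tilde f)=\operatorname{div}_w(\mathcal J\Theta G+Z\tilde f)+\mathcal Jh,\qquad|Z|+|\nabla_wZ|\lesssim\varrho^K.\tag{15}$$

Extend everything across $y_3=0$ by $(y,w)\mapsto(Oy,Ow)$. Scalars are extended evenly, vectors are multiplied by $O$, and $A$ is replaced by $OAO$. A test function plus its mirror image is specular, so (15) holds in distributions on the doubled domain. By the symmetry of $\sigma$, the extended $A$ is continuous across $y_3=0$. It therefore keeps its Lipschitz bound.

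**Lemma 3.** $\mathcal T$ is dense in $W=\{f\in V:T_0f\in V'\}$. Hence, for $f,g\in W$,
$$\langle T_0f,g\rangle=-\langle T_0g,f\rangle,\qquad \langle T_0f,\min(f,0)\rangle=0.$$

*Proof.* Use a partition of unity in $x$ and a radial cutoff in $p$. By (15), the extended function $\tilde f$ has compact support, lies in $L^2_yH^1_w$, and has $w\cdot\nabla_y\tilde f\in L^2_yH_w^{-1}$.

Mollify with radial kernels, first in $y$ and then in $w$. The first mollification commutes with $w\cdot\nabla_y$. After it $\nabla_y\tilde f\in L^2$, so the second also converges in the graph norm. The approximants are mirror symmetric, so they pull back to $\mathcal T$. Both identities hold on $\mathcal T$ and pass to the limit. ∎

**Lemma 4.**

(i) Let $2\le r_-\le r\le r_+\le\infty$ with $r<\infty$, and suppose consecutive reciprocals differ by at most $1/14$. For each $\kappa\ge0$ there is $\theta$ such that every $f\in V$ with $(T+L)f=D^*G+h$ satisfies
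$$\|f\|_{1;r,\kappa}+\|f\|_{r_+,\kappa}\lesssim\|G\|_{r,\kappa}+\|h\|_{r_-,0}+\|f\|_{2,\theta}.$$

(ii) There is $K_0$ such that, if $f\in C_tL^2\cap L^2_{t,\rm loc}V$ and $(\partial_t+T_0)f=g\in L^2_{t,\rm loc}V'$, then
$$\|f(t)\|_{7/3,-K_0}\lesssim t^{-3/7}e^{-t}\|f(0)\|+\int_0^t\frac{e^{-(t-\tau)}}{(t-\tau)^{13/14}}\big(\|f\|_V+\|g\|_{V'}\big)d\tau.$$

Finiteness of the left sides is part of the claim. In (i), $G$ and $\nabla_pf$ carry the same weight, which lets us treat the quasilinear term as a perturbation.

*Proof.* (i) We first show that, for $\kappa\in\mathbb R$ and $\nu\ge0$, there is $\theta$ such that (14) implies
$$\|f\|_{1;r,\kappa}+\|f\|_{r_+,\nu}\lesssim\|G\|_{r,\kappa}+\|h\|_{r_-,-\nu}+\|f\|_{r,\theta}.\tag{16}$$
The proof allows an additional source in (14), measured in the norm $\|\cdot\|_{r,\kappa}$.

Localize to a chart. The function $1-|v|^2\approx\varrho^{-2}$ is Lipschitz in $(y,w)$. Hence there is a Whitney cover with bounded overlap, by balls $\mathcal B_i$ of radius $c\varrho_i^{-K}$, on which $\varrho\approx\varrho_i$ and
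$$|A_i^{-1/2}AA_i^{-1/2}-\mathrm{Id}|\le\eta_0.$$
Here $A_i$ is the value at the centre, and $\eta_0$ is a small constant of our choice.

Let $\zeta_i$ be a subordinate partition of unity whose first two derivatives are $O(\varrho_i^K)$. Put $g_i=\zeta_i\tilde f$. Write first-order commutators in divergence form. For $\lambda\ge1$ we obtain
$$
\begin{aligned}
(\lambda+w\cdot\nabla_y-\operatorname{div}_wA_i\nabla_w)g_i={}&\operatorname{div}_w\big((A-A_i)\nabla_wg_i+\zeta_i\mathcal J\Theta G+O(\varrho_i^K|f|)\big)\\
&+\lambda g_i+O\big(\varrho_i^K(|h|+|G|+|f|)\big),
\end{aligned}
$$
with all sources supported in $\mathcal B_i$.

The substitution $(y,w)=(A_i^{1/2}\hat y,A_i^{1/2}\hat w)$ reduces the left side to the operator in (F3). For small $\eta_0$, a Neumann series in $L^2\cap L^r$ removes the term containing $A-A_i$. Uniqueness in $L^2$ identifies its sum with the gradient of $g_i$.

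Since $|A_i^{-1/2}\Theta G|\approx|G|$ and $\frac12-\frac6{14}=\frac1{14}$, (F3) gives
$$
\begin{aligned}
\|A_i^{1/2}\nabla_wg_i\|_{L^r}+\lambda^{1/14}\varrho_i^{-K}\|g_i\|_{L^{r_+}}\lesssim{}&\|\mathcal JG\|_{L^r(\mathcal B_i)}+\lambda\varrho_i^K\|f\|_{L^r(\mathcal B_i)}\\
&+\lambda^{-1/14}\varrho_i^K\big(\|h\|_{L^{r_-}(\mathcal B_i)}+\|G\|_{L^r(\mathcal B_i)}\big).
\end{aligned}
$$
Take $\lambda$ to be a large power of $\varrho_i$. Multiply by $\varrho_i^{\kappa-5+5/r}$ and take the $\ell^r$ norm in $i$. Since $\ell^{r_-}\subset\ell^r\subset\ell^{r_+}$ and $|A^{1/2}\nabla_wf|\approx|\nabla_pf|$, this proves (16).

The equation $(T+L)f=D^*G+h$ has the form (14), with $-G$ in place of $G$. It has an extra flux $O(|f|+|\mathcal Kf|)$ and an extra source $O(|G|+|f|+|\mathcal Kf|)$. By (9), estimate (16) holds for this equation too.

It remains to lower the exponent in $\|f\|_{r,\theta}$. Let $1/r'=\min(1/2,1/r+1/14)$. Apply (16) with exponents $(\min(r_-,r'),r',r)$, weight $\kappa-2$, and large $\nu$. By (7), the sources are controlled by $\|G\|_{r,\kappa}+\|h\|_{r_-,0}$. After finitely many such steps, all with weight $\kappa-2$, the remaining norm of $f$ is a weighted $L^2$ norm.

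(ii) The same localization gives
$$(\partial_t+2+w\cdot\nabla_y-\Delta_w)g_i=\operatorname{div}_wH_i+h_i,\qquad\sum_i\varrho_i^{-2K}\|(H_i,h_i)\|^2\lesssim\|f\|_V^2+\|g\|_{V'}^2.$$
Apply Duhamel's formula, (F3) from $L^2$ to $L^{7/3}$, and Minkowski's inequality in $\ell^2$. ∎

## 4. The linearized system

### 4.1 Solvability and conservation laws

In this section $G$ is a given source in (3). The form of $1+T+L$ is $V$-coercive on $\mathcal T$. By Lions' variant of the Lax–Milgram theorem and Lemma 3, $1+T+L$ is an isomorphism $W\to V'$. So $T+L$ is maximal accretive on $L^2$.

The operator in (3) is a bounded perturbation of the direct sum of $T+L$ and the skew-adjoint Maxwell operator. It therefore generates a semigroup. Approximation and the $L^2$ energy estimate give a unique solution for each $U(0)\in\mathcal H$ and $G\in L^2_{t,\rm loc}L^2$. Testing with $\sqrt{M_s}\varphi(x)$ gives the continuity equations, so the constraints defining $\mathcal H$ persist.

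Suppose $G\in H^m_{t,\rm loc}L^2$ and the datum is compatible, with $\partial_t^kG(0)$ in place of $G_k$. Then $U\in C^m_t\mathcal H$, and $\partial_t^kU$ solves (3) with source $\partial_t^kG$ and datum $U_k$. To see this, solve for the $m$-th derivative and integrate in time.

Since $|u|<1$, the expression
$$\|U\|_{\mathcal H}^2=\|f\|^2+\beta\int(E'\cdot\overline E+H'\cdot\overline B)$$
defines an equivalent Hilbert norm. For real fields the last term is $2\beta Q_{1,-u}(\Psi)$.

Expand the invariants as $\mathcal I=\mathcal I_*+\Lambda U+Q(\Psi)$. Here $\Lambda$ is linear and bounded on $\mathcal H$, and $Q$ has only the components $Q_{c,R}$. Explicitly,
$$\Lambda_{c,R}U=\iint(cp_0+R\cdot p)\sqrt Mf+\int(cE_*+B_*\times R)\cdot E+(cB_*+R\times E_*)\cdot B.$$
Solutions satisfy
$$\frac12\frac d{dt}\|U\|_{\mathcal H}^2+(Lf,f)=(G,Df),\qquad\frac d{dt}\Lambda_{c,R}U=\iint\sqrt M\,G\cdot(R+cv).\tag{17}$$

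The first identity follows from Lemma 3 and (12), after mollification in time.

For the second, test (3) with $\sqrt M(cp_0+R\cdot p)$. Use $\beta(v-u)M=-\nabla_pM$, which also gives $j_*=\rho_*u$ for the equilibrium current and charge. The terms not containing $G$ are
$$\int c(j\cdot E_*+j_*\cdot E)+R\cdot(\rho E_*+\rho_*E+j\times B_*+j_*\times B).$$
They cancel against the polarized form of (12).

The other components of $\Lambda U$ are constant, by the continuity equations and the laws of Ampère and Faraday.

### 4.2 Rigidity

In the rest of this section functions are complex valued.

**Lemma 5.** Let $U\in\mathcal H$ satisfy $\Lambda U=0$ and
$$f_s=\sqrt{M_s}(\mu_s+e_s\chi+b\cdot p+cp_0).$$
Here $\mu_s,c$ are constants, $b\in\mathcal R\otimes\mathbb C$, and $\chi\in H^1$ is constant on each $\Gamma_i$. Suppose that
$$\beta E'-cE_*-B_*\times b=\nabla\chi$$
and that $Y=\beta H'-cB_*-b\times E_*$ is curl-free. Then $U=0$.

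*Proof.* Subtract $\Lambda_{c,b}\overline U=0$ from $\|U\|_{\mathcal H}^2$. This gives
$$\|U\|_{\mathcal H}^2=\sum_s\mu_s\iint\sqrt{M_s}\,\overline{f_s}+\int(\chi\overline\rho+\nabla\chi\cdot\overline E)+\int Y\cdot\overline B.$$
The first term vanishes because the masses do.

The second term equals $\sum_i\chi|_{\Gamma_i}\int_{\Gamma_i}\overline E\cdot\mathbf n$. It vanishes because the wall charges do; for $\Gamma_0$ this follows from Gauss's law.

In the third term, $Y$ is a gradient plus an element of $\mathfrak H$, and $B$ is orthogonal to both. ∎

### 4.3 The frequency estimate

**Proposition 6.** Let $\omega\in\mathbb R$. Suppose $U\in\mathcal H$, with $f\in V$, is a weak solution of
$$(i\omega+T+L)f-\beta e\sqrt M(v-u)\cdot E'=g,\quad i\omega E-\operatorname{curl}B+j=g_E,\quad i\omega B+\operatorname{curl}E=g_B.$$
Put $d=\|f^\perp\|_V+\|g\|_{V'}+\|(g_E,g_B)\|$. Then, uniformly in $\omega$,
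$$\langle\omega\rangle\|f\|+\|\Psi\|\lesssim\langle\omega\rangle d+|\Lambda U|.$$

*Proof.* **Step 1: the macroscopic part.** Write $Pf=\sqrt{M_s}(a_s+b\cdot p+cp_0)$. For each species, the fourteen functions $p_0,\ p_k,\ p_kp_l/p_0,\ v_k,\ 1$ are linearly independent. Test the kinetic equation with $M_s^{-1/2}\varphi(p)$, where $\varphi\in C_c^\infty$ runs over a dual family.

Using $TM=0$, we find that each of
$$
\begin{gathered}
i\omega c,\qquad i\omega b+\nabla c,\qquad\operatorname{sym}\nabla b,\\
\nabla a_s-e_s(\beta E'-cE_*-B_*\times b),\qquad i\omega a_s+e_s(\beta u\cdot E+b\cdot E_*)
\end{gathered}\tag{18}
$$
has the form $i\omega k_0+\operatorname{div}k_1+k_2$ in $\mathcal D'(\Omega)$, with $\|(k_0,k_1,k_2)\|\lesssim d$.

Multiply by $e^{i\omega t}$ and work on $(0,1)\times\Omega$. Each expression in (18) is then $O(d)$ in the space-time $H^{-1}$ norm.

The first line of (18) gives the components of the space-time symmetric gradient of $e^{i\omega t}(c,b)$. The second gives the space-time gradient of $e^{i\omega t}a_s$, up to undifferentiated terms.

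Let $Z$ collect $a_s,b,c$ and these undifferentiated terms. The map $U\mapsto Z$ is bounded and linear on $L^2$. By (F2),
$$\|Pf\|\lesssim d+\|e^{i\omega t}Z\|_{H^{-1}_{t,x}}\lesssim d+\min\big(|\omega|^{-1}\|U\|,\ \|Z\|_{H^{-1}(\Omega)}\big).\tag{19}$$

**Step 2: large frequencies.** We claim that, for large $|\omega|$,
$$\|\Psi\|\lesssim|\omega|d+\|f\|.\tag{20}$$
We may assume $\|\Psi\|\ge d+\|f\|$. Maxwell's equations, (F1) and the trace inequality $\|\Psi\|^2_{L^2(\partial\Omega)}\lesssim\|\Psi\|\|\Psi\|_{H^1}$ give
$$\|\nabla\Psi\|\le(|\omega|+C)\|\Psi\|.$$
Put $\Xi=(i\omega+\mathcal L_u)\Psi$. Since $\max|u|<1$, for large $|\omega|$ we get
$$|(\Xi,\Psi)|\ge c_0|\omega|\|\Psi\|^2,\qquad\|\Xi\|\le3|\omega|\|\Psi\|.\tag{21}$$

Let $\chi=a_1/e_1$. By (18),
$$\beta E'=\nabla\chi+K_1,\qquad \beta u\cdot E=-i\omega\chi+K_2.$$
Each $K_i$ has the form $i\omega k_0+\operatorname{div}k_1+k_2$, with $\|(k_0,k_1)\|\lesssim d$ and $\|k_2\|\lesssim d+\|f\|$. By (13) and Faraday's law,
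$$\Xi=\big(i\omega E'+\nabla(u\cdot E)-u\times g_B,\ \ g_B-\operatorname{curl}E'\big).$$
The function $\chi$ cancels from this expression, leaving
$$\beta\Xi=(i\omega K_1+\nabla K_2,\ -\operatorname{curl}K_1)+O(|g_B|).\tag{22}$$

Fix a small $\eta_0>0$ and put $\delta=\eta_0/|\omega|$. Let $\Psi_\delta\in C_c^\infty(\Omega)$ be the mollification at scale $\delta$ of $\Psi\,1_{\{\operatorname{dist}(x,\partial\Omega)>2\delta\}}$. The standard boundary-strip and mollifier estimates give
$$\|\Psi-\Psi_\delta\|^2\lesssim\delta\|\Psi\|\|\Psi\|_{H^1}+\delta^2\|\Psi\|^2_{H^1}\lesssim\eta_0\|\Psi\|^2,\qquad\|\nabla^k\Psi_\delta\|\lesssim\delta^{-k}\|\Psi\|.$$
For small fixed $\eta_0$, (21) and (22) imply
$$\tfrac{c_0}2|\omega|\|\Psi\|^2\le|(\Xi,\Psi_\delta)|\lesssim(\omega^2d+|\omega|\|f\|)\|\Psi\|.$$
This is (20). Inserting it in (19) gives $\|f\|\lesssim d+|\omega|^{-1}\|f\|$. The proposition follows for large $|\omega|$.

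**Step 3: bounded frequencies.** Suppose the estimate fails on a bounded set of frequencies. Then there are $\omega_n\to\omega$ and solutions with $\|U_n\|=1$ and $d_n+|\Lambda U_n|\to0$.

Pass to a weak limit $U$. By (F1), $\Psi_n$ converges strongly. If $U=0$, then $Z_n\to0$ in $H^{-1}$, and (19) gives $\|U_n\|\to0$. So $U\ne0$.

The limit solves the homogeneous system, with $f=Pf$ and $\Lambda U=0$. All expressions in (18) vanish. The first line shows that $c$ is constant, $b$ is a rigid motion, and $\omega c=0$, $\omega b=0$. The second shows that $a_s=\mu_s+e_s\chi$, with $\chi=a_1/e_1$, and
$$\nabla\chi=\beta E'-cE_*-B_*\times b,\qquad i\omega\chi+\beta u\cdot E+b\cdot E_*=0.$$

In particular $f$ is $H^1$ in $x$, so the weak formulation gives $\int_{\partial\Omega}\int(v\cdot\mathbf n)f\varphi=0$ for all $\varphi\in\mathcal T$. Choosing $\varphi=M^{-1/2}\varphi_1(x)\varphi_2(|p|)$ yields $b\cdot\mathbf n=0$. Hence $\nabla\chi$ is normal on $\partial\Omega$, and $\chi$ is constant on each $\Gamma_i$.

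It remains to check that the field $Y$ of Lemma 5 is curl-free. Integration by parts in $p$ gives $\beta(j-\rho u)=\rho_*b+cj_*$. By (13) and Maxwell's equations,
$$
\begin{aligned}
\operatorname{curl}Y&=\beta(i\omega E+\mathcal L_uE)+\mathcal L_bE_*\\
&=i\omega\beta E'+\nabla(\beta u\cdot E+b\cdot E_*)\\
&=i\omega(cE_*+B_*\times b)=0.
\end{aligned}
$$
Lemma 5 gives $U=0$, a contradiction. ∎

In Step 3 and in Lemma 2, the equilibrium may also vary along a convergent sequence. All constants are therefore uniform on compact sets of equilibria.

## 5. Estimates with several time derivatives

Choose weights recursively. Put $\theta_0=0$ and $\kappa_\ell=\theta_{\ell-1}+4$. Then take $\theta_\ell\ge\kappa_\ell$ large enough for Lemma 4(i) with
$$\kappa=\kappa_\ell,\qquad(r_-,r,r_+)=\big(\min(\bar r_{\ell-1},14),\ r_\ell,\ \bar r_\ell\big).\tag{23}$$
For $n\le m$ define
$$
\begin{aligned}
\mathcal E_n&=\sum_{\ell=0}^n\|\partial_t^{n-\ell}U\|_{2,\theta_\ell},\\
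\mathcal D_n&=\sum_{\ell=0}^n\|\partial_t^{n-\ell}f\|_{1;2,\theta_\ell}+\sum_{k<n}\|\partial_t^k\Psi\|,\\
\mathcal Z_n&=\sum_{\ell=1}^n\big(\|\partial_t^{n-\ell}f\|_{1;r_\ell,\kappa_\ell}+\|\partial_t^{n-\ell}f\|_{\bar r_\ell,\kappa_\ell}\big).
\end{aligned}
$$
With all time norms taken over $[t_0,\infty)$, put
$$\|U\|_{X_n(t_0)}=\|\mathcal E_n\|_{L^\infty}+\|\mathcal D_n\|_{L^2}+\|\mathcal Z_n\|_{L^2\cap L^\infty}+\big\|\|\partial_t^nf\|_{7/3,-K_0}\big\|_{L^2+L^\infty},$$
$$\|G\|_{Y_n(t_0)}=\sum_{\ell=0}^n\big\|\|\partial_t^{n-\ell}G\|_{2,\theta_\ell}\big\|_{L^2}+\sum_{\ell=1}^n\big\|\|\partial_t^{n-\ell}G\|_{r_\ell,\kappa_\ell}\big\|_{L^2\cap L^\infty}.$$
Let $X_n$ be the Banach space of $U\in C^n_t\mathcal H$ with finite norm. By (7), $X_m\subset X_n$.

For solutions of Maxwell's equations, (F1) and Sobolev embedding give
$$\|\Psi\|_{L^6}\lesssim\|\partial_t\Psi\|+\|U\|,\qquad\|\Psi\|_{L^\infty}\lesssim\|\partial_t\Psi\|_{L^6}+\|U\|_{4,0}.\tag{24}$$
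The same bounds hold for time derivatives. Consequently
$$\sup_t\|\partial_t^{n-\ell}U\|_{\bar r_\ell,\kappa_\ell}\lesssim\|U\|_{X_n},\qquad1\le\ell\le n.\tag{25}$$

**Proposition 7.** Let $1\le n\le m$. Suppose that $\partial_t^kU$ solves (3) with source $\partial_t^kG$ for each $k\le n$. Then
$$\|U\|_{X_n(t_0)}\lesssim\mathcal E_n(t_0)+\|G\|_{Y_n(t_0)}+\|\Lambda U\|_{H^{n-1}(t_0,\infty)}.$$

*Proof.* **Step 1: unweighted norms.** On $[t_0,t_1]$ with $t_1\ge t_0+2$, put
$$N_1^2=\sum_{k\le n}\Big(\sup\|\partial_t^kU\|^2+\int\|\partial_t^kf^\perp\|_V^2\Big),\qquad N_2^2=\sum_{k\le n}\int\|\partial_t^kf\|_V^2+\sum_{k<n}\int\|\partial_t^k\Psi\|^2.$$
By (17) and Lemma 2, $N_1^2\lesssim\mathcal E_n(t_0)^2+\|G\|_{Y_n}N_2$.

Take $\zeta\in C_c^\infty(t_0,t_1)$ equal to $1$ on $[t_0+1,t_1-1]$, with derivatives bounded independently of $t_0,t_1$. For $k<n$, the function $\zeta\partial_t^kU$ solves (3) with source $\zeta\partial_t^kG$ and the extra source $\zeta'\partial_t^kU$. Apply Proposition 6 to its Fourier transform in time, and use Plancherel's theorem. The two end intervals are controlled by $N_1$. This gives
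$$N_2\lesssim N_1+\|G\|_{Y_n}+\|\Lambda U\|_{H^{n-1}}.$$
Combine the two inequalities and let $t_1\to\infty$.

**Step 2: weights.** For $k=n-\ell$ with $\ell\ge1$, test the kinetic equation with $\varpi^2\partial_t^kf$, where $\varpi=\min(\langle p\rangle,N)^{\theta_\ell}$. Use Lemmas 2 and 3, the bound $|\nabla\varpi|\lesssim\varpi/\langle p\rangle$, and
$$\|\langle p\rangle^{-1/2}\varpi g\|\le\eta_0\|\varpi g\|+C_{\eta_0}\|g\|.$$
We obtain
$$\frac d{dt}\|\varpi\partial_t^kf\|^2+c\|\varpi\partial_t^kf\|_V^2\lesssim\|\partial_t^kU\|^2+\|\varpi\partial_t^kG\|^2.$$
Since $k<n$, the right side is integrable by Step 1. Letting $N\to\infty$ controls $\mathcal E_n$ and $\mathcal D_n$.

**Step 3: integrability.** For $\ell=1,\dots,n$ in turn, put $k=n-\ell$. Apply Lemma 4(i) to $\partial_t^kf(t)$, with parameters (23) and
$$h=-\partial_t^{k+1}f+\beta e\sqrt M(v-u)\cdot\partial_t^kE'.$$
We need to control $\|h\|_{r_-,0}$ in $L^2_t\cap L_t^\infty$.

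The first term of $h$ is controlled by Step 1 if $\ell=1$, and by the preceding value of $\ell$ otherwise.

The field term is controlled by Step 1 if $\ell=1$, and by the first bound in (24) if $\ell=2,3$. If $\ell\ge4$, first apply Lemma 4(i) with the parameters for $\ell=2$. This controls $\|\partial_t^kf\|_{4,0}$, and the second bound in (24) then controls the field term. Thus $\mathcal Z_n$ is controlled.

**Step 4: top order.** We have
$$\|(\partial_t+T_0)\partial_t^nf\|_{V'}\lesssim\|\partial_t^nf\|_V+\|\partial_t^nG\|+\|\partial_t^n\Psi\|.$$
The right side is controlled in $L^2_t+L^\infty_t$. Lemma 4(ii) bounds the last term of the $X_n$ norm. ∎

**Lemma 8.** Let $m\ge4$ and $1\le n\le m$. Suppose $U\in X_m$ satisfies Maxwell's equations and $\tilde U=(\tilde f,\tilde\Psi)\in X_n$. Then
$$\|\mathcal G(U,\tilde f)\|_{Y_n}+\|Q(\Psi,\tilde\Psi)\|_{H^{n-1}}\lesssim\|U\|_{X_m}\|\tilde U\|_{X_n},$$
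where $Q(\cdot,\cdot)$ is the symmetric bilinear form of $Q$.

*Proof.* The bound for $Q$ follows from Leibniz' rule, since $\partial_t^k\tilde\Psi\in L^2_tL^2$ for $k<n$.

The derivative $\partial_t^{n-\ell}\mathcal G$ is a sum of terms $\mathcal G(\partial_t^{m-\ell_1}U,\partial_t^{n-\ell_2}\tilde f)$, with $\ell_1+\ell_2=m+\ell$ and $\ell_1,\ell_2\ge\ell$. If $\ell_1,\ell_2\ge1$, then
$$1/\bar r_{\ell_1}+1/r_{\ell_2}\le1/r_\ell.\tag{26}$$
Indeed, the left side equals $1/r_{\ell_2}$ if $\ell_1\ge4$. It equals $1/r_{\ell_1}$ if $\ell_1\le3$ and $\ell_2\ge4$. If both are at most $3$, it equals $(15-2m-2\ell)/14\le(7-2\ell)/14$.

There are three cases.

- If $\ell_2=\ell$, then $\ell_1=m$. Use (10a) and (25).
- If $\ell_2>\ell$ and $\ell_1\ge1$, use (10b), (25) and (26). The weights fit because $\kappa_{\ell_2}\ge\theta_\ell+4$.
- If $\ell_1=0$, then $\ell=0$ and $\ell_2=n=m$. By (10b) for the collision part and Hölder's inequality for the field part,
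$$\|\mathcal G(\partial_t^mU,\tilde f)\|\lesssim\|\partial_t^mf\|_{7/3,-K_0}\|\tilde f\|_{1;14,4}+\|\partial_t^m\Psi\|\|\tilde f\|_{\infty,2}.$$
In each product the first factor lies in $L^2_t+L^\infty_t$ and the second in $L^2_t\cap L^\infty_t$. ∎

## 6. Proof of Theorem 1(A)

Take $\theta=\theta_m+6$. By (7), $\mathcal E_m(0)\lesssim\varepsilon$. By (10b) and (26),
$$\|G_{m-\ell}\|_{r_\ell,\theta-4}\lesssim\varepsilon^2,\qquad1\le\ell\le m.$$
Equality of the invariants means $\Lambda U_0=-Q(\Psi_0)$. We may assume $\varepsilon>0$.

**A first approximation.** We construct an element of $X_m$ with the prescribed initial derivatives.

For $k=m-\ell<m$ put $g_k=\varepsilon^{-2}\langle p\rangle^{\theta-4}|G_k|$. Let $\lambda_k(x,p)=\max(1,g_k)^{r_\ell/7}$ if $\ell\le3$, and $\lambda_k=1$ otherwise. Choose $\zeta\in C_c^\infty([0,1))$ equal to $1$ near $0$, and set
$$G^\flat=\sum_{k<m}\frac{t^k}{k!}\zeta(\lambda_kt)G_k.$$
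Then $\partial_t^kG^\flat(0)=G_k$. The $(m-\ell')$-th derivative of the $k$-th term is $O(|G_k|\lambda_k^{\ell-\ell'})$, and it is supported in $t\le1/\lambda_k$.

Where $\lambda_k=1$, its contribution to the $Y_m$ norm is $O(\varepsilon^2)$ by (7). The set $\{\lambda_k>1\}$ has bounded measure, and on it
$$g_k\lambda_k^{\ell-\ell'}\le g_k^{r_\ell/r_{\ell'}}\quad(\ell'\ge1),\qquad g_k\lambda_k^{\ell-1/2}=g_k^{r_\ell/2}.$$
The first relation controls the norms with $\ell'\ge1$, and the second controls the $L^2_tL^2$ norm with $\ell'=0$. Hence $\|G^\flat\|_{Y_m}\lesssim\varepsilon^2$.

Now add to $G^\flat$ the term $\zeta_1(t)\sqrt M(R+cv)$, where $\zeta_1\in C_c^\infty(1,2)$ has integral one. The form $\iint M|R+cv|^2$ is positive definite. By (17), we can therefore choose $(c,R)=O(\varepsilon^2)$ so that the solution $U^\flat$ of (3), with this source and datum $U_0$, has $\Lambda U^\flat=0$ for $t\ge2$. Proposition 7 gives $\|U^\flat\|_{X_m}\lesssim\varepsilon$.

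**Existence.** Let $\mathfrak B$ be the set of $\tilde U\in X_m(0)$ that satisfy Maxwell's equations in (3), with
$$\partial_t^k\tilde U(0)=U_k\quad(k\le m),\qquad\|\tilde U\|_{X_m}\le C_1\varepsilon.$$
This set is closed. For large $C_1$ it contains $U^\flat$.

Map $\tilde U\in\mathfrak B$ to the solution $U$ of (3) with datum $U_0$ and source $\mathcal G(\tilde U,\tilde f)$. By §4.1, $\partial_t^kU(0)=U_k$. By (11), (12) and (17),
$$\Lambda U(t)=-Q(\tilde\Psi(t))\quad\text{for all }t.$$
Proposition 7 and Lemma 8 give $\|U\|_{X_m}\le C\varepsilon+C(C_1\varepsilon)^2$. Applied to differences, they give the Lipschitz constant $CC_1\varepsilon$.

For large $C_1$ and small $\varepsilon$, the map is a contraction of $\mathfrak B$. Its fixed point is a global solution satisfying (5).

**Decay.** For $1\le n\le m$, Proposition 7 and Lemma 8 give
$$\|U\|_{X_n(\tau)}\lesssim\mathcal E_n(\tau)+\varepsilon\|U\|_{X_n(\tau)}.$$
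We absorb the last term. Since $\mathcal E_{n-1}\lesssim\mathcal D_n$,
$$\sup_{t\ge\tau}\mathcal E_n(t)+\|\mathcal E_{n-1}\|_{L^2(\tau,\infty)}\lesssim\|U\|_{X_n(\tau)}\lesssim\mathcal E_n(\tau).\tag{27}$$

Suppose $\mathcal E_n(t)\lesssim\varepsilon(1+t)^{-(m-n)/2}$, which is true for $n=m$. For $t\ge2$, (27) provides $\tau\in[t/2,t]$ with
$$\mathcal E_{n-1}(\tau)\lesssim t^{-1/2}\mathcal E_n(t/2)\lesssim\varepsilon t^{-(m-n+1)/2}.\tag{28}$$
If $n\ge2$, then (27) at order $n-1$ carries this bound to time $t$. This proves (6) for $k\ge1$.

For $k=0$, put $y=\|U\|_{4,0}^2$. By (11), $|(G,DPf)|\lesssim y\|U\|$. Splitting $f=f^\perp+Pf$ and using (10a) and (10b) gives $\|G\|\lesssim\varepsilon\|f^\perp\|_V+y$. So (17) and Lemma 2 yield
$$\frac d{dt}\|U\|_{\mathcal H}^2\lesssim y\|U\|+y^2.$$
By (24) and (27), for $t\ge\tau$,
$$\|U(t)\|\lesssim\|U(\tau)\|+\|y\|_{(L^1\cap L^2)(\tau,\infty)}\lesssim\|U(\tau)\|+\mathcal E_2(\tau)^2.$$
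Choose $\tau$ as in (28) with $n=1$. Since $m\ge4$, we have $\mathcal E_2(\tau)^2\lesssim\varepsilon^2t^{-(m-2)}\le\varepsilon^2t^{-m/2}$. This completes (6).

**Uniqueness.** Let $\tilde U$ be another solution in the stated class. The difference $\hat U=U-\tilde U$ has zero datum and source
$$\hat G=\mathcal G(U,\hat f)+\mathcal G(\hat U,\tilde f).$$
Let $N=\|\hat G\|_{L^2(0,\tau;L^2)}$ with $\tau\le1$. On this interval, (17) and Lemma 4(ii) give
$$\|\hat U\|_{L^\infty_tL^2}+\|\hat f\|_{L^2_tV}\lesssim N,\qquad\big\|\|\hat f\|_{7/3,-K_0}\big\|_{L^2_t}\lesssim\tau^{1/14}N.$$
Estimating $\hat G$ as in Lemma 8, we get $N\le(C\varepsilon+C_{\tilde U}\tau^{1/14})N$. So $N=0$ for small $\tau$, and we iterate.

**Positivity.** The density satisfies
$$\partial_tF+T_0F=\operatorname{div}_p\big((\sigma+\sigma[f])\nabla_pF-ZF\big),$$
where the matrix is uniformly elliptic and $Z$ is bounded, by (5) and (9). Test with $\min(F,0)$, and use Lemma 3 and Gronwall's inequality.

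**Strong regularity.** By (8) and the $X_m$ bound, at each time
$$T_0f-\operatorname{div}_p\big((\sigma+\sigma[f])\nabla_pf\big)=h,\qquad\|h\|_{2,\theta_1}+\|f\|_{1;2,\theta_1}\lesssim\varepsilon.$$
Localize and change variables as in Lemma 4. The pieces satisfy
$$g_i=\mathsf R_\lambda\big(\operatorname{div}_w(a_i\nabla_wg_i)+h_i\big),\qquad|a_i|\lesssim\eta_0+\varepsilon,\qquad|\nabla_wa_i|\lesssim\varrho_i^K.$$
Here $h_i$ is supported in $\mathcal B_i$ and $|h_i|\lesssim\lambda\varrho_i^K(|h|+|f|+|\nabla_pf|)$.

Take $\lambda$ to be a large multiple of a fixed power of $\varrho_i$. By (F3), the right side is a contraction on both $L^2_yH^1_w$ and $L^2_yH^2_w$, with the norms $\sum_k\lambda^{-k/2}\|\nabla_w^kg\|$. Summing over $i$ gives
$$\|\nabla_p^2f\|\lesssim\|h\|_{2,K}+\|f\|_{1;2,K}.$$
This $K$ does not depend on the weights of §5, so we may take $\theta_1\ge K$ there. The equation then gives $T_0f\in L^\infty_tL^2$. ∎

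## 7. Nearby equilibria and proof of Theorem 1(B)

**Proposition 9.** For every $\mathcal I$ near $\mathcal I_*$ there is a thermal equilibrium with invariants $\mathcal I$. It depends on $\mathcal I$ in a $C^1$ way, and it equals $(M,E_*,B_*)$ at $\mathcal I=\mathcal I_*$.

*Proof.* **Parameters.** Consider tuples $(\mu,\beta,w,\chi,Y)$, where:

- $\mu_s,\beta\in\mathbb R$ and $w\in\mathcal R$, with $\max|w|<\beta$;
- $\chi\in W^{2,6}$ is constant on each $\Gamma_i$ and zero on $\Gamma_0$;
- $Y\in W^{1,6}$ is curl-free and tangent to $\partial\Omega$.

Define a state by
$$F_s=e^{\mu_s+e_s\chi-\beta p_0+w\cdot p},\qquad\beta\mathbf E+w\times\mathbf B=\nabla\chi,\qquad\beta\mathbf B-w\times\mathbf E=Y.\tag{29}$$
Put $u=w/\beta$, $\gamma^2=(1-|u|^2)^{-1}$ and $\Pi=\gamma^2(\mathrm{Id}-u\otimes u)$. Solving (29) gives
$$\beta\mathbf E=\Pi\nabla\chi-\gamma^2u\times Y,\qquad\beta\mathbf B=\Pi Y+\gamma^2u\times\nabla\chi.$$
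These fields satisfy the conductor conditions.

The given equilibrium has the form (29). Indeed, $TM=0$ says that $\nabla\alpha_s=\beta e_s(E_*+u\times B_*)$ and $u\cdot E_*=0$. Then (13) and $j_*=\rho_*u$ show that $B_*-u\times E_*$ is curl-free.

**Local inversion.** Consider the smooth map
$$\mathcal F=\Big(\operatorname{div}\mathbf E-\int eF\,dp,\ \ \operatorname{div}\mathbf B,\ \ \mathcal I\Big).$$
Its first two components lie in $L^6$ and in the mean-zero subspace of $L^6$.

Write $Y=\nabla\psi+\mathfrak h$, with $\mathfrak h\in\mathfrak H$, $\partial_{\mathbf n}\psi=0$ and $\int\psi=0$. For curl-free $Z$ we have $\operatorname{div}(\gamma^2u\times Z)=Z\cdot\operatorname{curl}(\gamma^2u)$.

Hence, up to compact terms, the derivative of $\mathcal F$ consists of the Dirichlet problem for $\chi$ and the Neumann problem for $\psi$, both for the operator $\beta^{-1}\operatorname{div}\Pi\nabla$. These are isomorphisms on a $C^{1,1}$ domain [Gr, §2.4]. The remaining parameters $\mu,\beta,w,\chi|_{\Gamma_i},\mathfrak h$ are equal in number to the invariants. So the derivative is Fredholm of index zero.

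An element of its kernel induces a variation $U\in\mathcal H$ with $\Lambda U=0$. Differentiating (29) gives exactly the hypotheses of Lemma 5, with $c=-\dot\beta$ and $b=\dot w$. So $U=0$, and by (29) the variation of the parameters vanishes.

The inverse function theorem now solves $\mathcal F=(0,0,\mathcal I)$ for $\mathcal I$ near $\mathcal I_*$.

**Stationarity.** Suppose two states (29) satisfy the divergence constraints and have the same $\mu,\beta,w$, wall charges and fluxes. Mark differences by hats. Integrating by parts as in Lemma 5 gives
$$2\beta Q_{1,-u}(\hat{\mathbf E},\hat{\mathbf B})=\int\nabla\hat\chi\cdot\hat{\mathbf E}+\hat Y\cdot\hat{\mathbf B}=-\iint e\hat\chi\hat F\le0.$$
So the two states coincide.

The rotations generated by $u$ preserve $\Omega$, each $\Gamma_i$, and $\mu,\beta,w$. They also preserve fluxes, because $\mathcal L_u\mathfrak h=\nabla(u\cdot\mathfrak h)$ is orthogonal to $\mathbf B$. By the uniqueness just proved, our state is invariant under these rotations:
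$$u\cdot\nabla\chi=0,\qquad\mathcal L_u\mathbf E=\mathcal L_u\mathbf B=0.$$
Taking curls in (29) and using (13) gives
$$\operatorname{curl}\mathbf E=0,\qquad\operatorname{curl}\mathbf B=u\int eF\,dp=\int evF\,dp.$$
The transport and Lorentz terms in (1) add up to $e(u\cdot\nabla\chi)F=0$. The collision term vanishes by (F4), and $F$ is specular because $w$ is tangent. Thus the state is a thermal equilibrium. ∎

*Proof of Theorem 1(B).* The invariants of the datum differ from $\mathcal I_*$ by $O(\varepsilon)$. Proposition 9 gives an equilibrium $(M^\infty,E^\infty,B^\infty)$ with those invariants. It lies at distance $O(\varepsilon)$ from the given one, inside a fixed compact family.

Relative to it, the initial derivatives of the perturbation are
$$f_0^\infty=\sqrt{M/M^\infty}\,f_0+\frac{M-M^\infty}{\sqrt{M^\infty}},\qquad f_k^\infty=\sqrt{M/M^\infty}\,f_k\quad(k\ge1).$$
The field $\Psi_0$ changes by $O(\varepsilon)$ in $L^\infty$, and the other $\Psi_k$ are unchanged. Compatibility is a property of the datum for (1), so it is preserved.

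Finally,
$$|\log(M/M^\infty)|+|\nabla_p\log(M/M^\infty)|\lesssim\varepsilon\langle p\rangle.$$
For small $\varepsilon$, the weight $e^{\delta|p|}$ absorbs these factors, so $[U_0^\infty]_{m,\theta}\lesssim\varepsilon$. Part (A) applies, with constants uniform over the compact family. ∎
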